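# A local Huygens principle for reaction–diffusion equations, and convergence to the minimal terrace in $\mathbb R^N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study invading solutions of $u_t=\Delta u+f(u)$ in $\mathbb R^N$. The initial support $U$ may be unbounded, and the zeros of $f$ need not be isolated, nondegenerate or stable. We prove that the gradient of the arrival time of a front, multiplied by its speed, is asymptotically an average of the directions from the almost nearest points of $U$. We deduce a necessary and sufficient condition on $U$ for all local limits of $u$ to be planar fronts or platforms of the minimal propagating terrace. For compactly supported data this removes the multistability hypotheses from the convergence theorem of Du and Matano. For unbounded supports it proves the one-dimensional symmetry conjecture of Hamel and Rossi for every $C^{1,\alpha}$ reaction, and for every $C^1$ reaction with $f'(0)\le 0$.

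## 1. Introduction

Let $f\in C^1([0,1])$ with $f(0)=f(1)=0$, and let $u$ solve
$$u_t=\Delta u+f(u)\quad (t>0,\ x\in\mathbb R^N),\qquad u(0,\cdot)=u_0 .$$
We assume throughout:

* **(H1)** For some $\theta\in(0,1)$ and $\rho>0$, the solution with datum $\theta\mathbf 1_{B_\rho}$ tends to $1$ locally uniformly.
* **(H2)** If $f'(0)>0$, then $f$ is $C^{1,\alpha}$ near $0$ for some $\alpha>0$.
* **(H3)** $0\le u_0\le1$, $u_0=0$ outside a nonempty set $U$, and $\inf_U u(t,\cdot)\to1$ as $t\to\infty$.

Hypothesis (H1) says only that invasion is possible. It is equivalent to $f>0$ just below $1$ together with $\int_s^1f>0$ for all $s\in[0,1)$; see [HR3, §2.1]. Hypothesis (H3) holds for every invading solution with compactly supported datum in $[0,1]$. It also holds for $u_0=\mathbf 1_U$ if every point of $U$ is within a fixed distance of a ball of radius $\rho$ contained in $U$.

Under (H1), Ducrot, Giletti and Matano [DGM, Theorem 1.10] proved that there is a *minimal terrace*. It consists of zeros $1=q_0>\dots>q_n=0$ of $f$, called *platforms*, speeds $0<c_1\le\dots\le c_n$, and fronts $\phi_k$ satisfying
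$$\phi_k''+c_k\phi_k'+f(\phi_k)=0,\quad \phi_k'<0,\quad \phi_k(-\infty)=q_{k-1},\quad \phi_k(+\infty)=q_k .$$
Define $P$ on $[0,1]$ by $P(\phi_k)=-\phi_k'$ and $P(q_k)=0$. The terrace has two further properties:

* $f>0$ just below each of $q_0,\dots,q_{n-1}$;
* every decreasing travelling front $\phi$ with values in $[0,1]$ satisfies $-\phi'\le P(\phi)$ (*minimality*).

Put $c(s)=c_k$ for $s\in[q_k,q_{k-1})$, and $c(1)=c_1$. For monostable, ignition and bistable reactions, $n=1$ and $\phi_1$ is the front of minimal speed.

The question is whether this one-dimensional object describes $u$ in $\mathbb R^N$.

### Previous results

For $N=1$, convergence to the terrace is known for very general $f$, by zero-number arguments [DGM, P1]. Poláčik [P2] treated planar-like data in $\mathbb R^N$.

For bounded $U$ and $N\ge2$, Jones' reflection argument [J] shows that level sets become locally flat, and Rossi [R] found the spreading speeds. Neither result identifies the profile. Convergence of the profile is known for particular classes, notably bistable reactions [Uc, MMN] and KPP reactions [D, RRR]. Du and Matano [DM] proved convergence to the terrace when $f'(0)<0$ and every zero that is asymptotically stable from below is linearly stable.

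For unbounded $U$, Hamel and Rossi determined the spreading sets when $n=1$ [HR1]. Write $d(x)=\operatorname{dist}(x,U)$, and let $\pi_x$ be the set of nearest points to $x$ in $\overline U$. They introduced the condition
$$\limsup_{d(x)\to\infty}\mathcal O(x)\le0,\qquad \mathcal O(x)=\sup_{\xi\in\pi_x,\ y\in U\setminus\{\xi\}}\frac{x-\xi}{|x-\xi|}\cdot\frac{y-\xi}{|y-\xi|}.\tag{1.1}$$
It holds for every set at finite Hausdorff distance from a convex set. Under (1.1), for $f>0$ with $f(s)/s$ nonincreasing, they proved that all local limits of $u$ are one-dimensional [HR2]. Their proof uses the subadditivity of $f$. They made two conjectures:

1. For every $f$ with the invasion property, these limits are one-dimensional, and either constant or strictly monotone [HR2, last section].
2. In the KPP case, the nonconstant limits are exactly the critical fronts in the limiting normal directions [HR3, (2.29)].

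Among related works, [GHR] shows that fronts occur among the limits along some sequences, [W] studies blow-downs of bistable and combustion entire solutions, and [GWZ] describes the entire solutions for concave $f$.

### New results

Let $\Omega$ be the set of locally uniform limits
$$w=\lim_{i\to\infty}u(t_i+\cdot,x_i+\cdot),\qquad t_i\to\infty,\quad x_i\in\mathbb R^N.\tag{1.2}$$
For $d(x)>0$, the directions from the almost nearest points of $U$ form the set
$$\mathcal N_\varepsilon(x)=\Big\{\frac{x-y}{|x-y|}:\ y\in U,\ |x-y|\le(1+\varepsilon)d(x)\Big\}.$$

**Theorem A (local Huygens principle).** *Let $w$ be given by (1.2). Then either $w$ is identically equal to a platform, or the following hold:*

* *$w_t>0$, the function $c(w)$ is a constant $c$, and $d(x_i)/t_i\to c$;*
* *for every $\varepsilon>0$ and every $(t,x)$,*
$$\operatorname{dist}\Big(-c\,\frac{\nabla w}{w_t}(t,x),\ \operatorname{conv}\mathcal N_\varepsilon(x_i)\Big)\to0\qquad(i\to\infty).$$

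No geometric assumption on $U$ is made here. For $a\in(0,1)$ define the arrival time
$$T_a(x)=\inf\{t>0:u(t,x)\ge a\},$$
and put $a_k=\phi_k(0)$.

**Theorem B (convergence to the terrace).** *The following are equivalent.*

1. *$\displaystyle\lim_{\varepsilon\to0}\limsup_{d(x)\to\infty}\operatorname{diam}\mathcal N_\varepsilon(x)=0$. (This is regarded as true if $d$ is bounded.)*
2. *Every element of $\Omega$ is a platform or a planar front $\phi_k(x\cdot e-c_kt+z)$, with $|e|=1$ and $z\in\mathbb R$.*

*When they hold,*
$$\sup_{x\in\mathbb R^N}\Big|u(t,x)-\sum_{k=1}^n\big[\phi_k\big(c_k(T_{a_k}(x)-t)\big)-q_k\big]\Big|\to0\qquad(t\to\infty).\tag{1.3}$$
*Moreover $T_{a_k}$ is $C^1$ where $d$ is large. As $d(x)\to\infty$, with $\xi\in\pi_x$,*
$$\frac{c_kT_{a_k}(x)}{d(x)}\to1,\qquad c_k\nabla T_{a_k}(x)-\frac{x-\xi}{|x-\xi|}\to0,\qquad T_{a_k}(x)-T_{a_{k+1}}(x)\to\infty.\tag{1.4}$$

**Corollary C (the Hamel–Rossi conjectures).** *Assume (1.1), with $d$ unbounded. Let $\mathcal E$ be the set of limit points of $(x-\xi)/|x-\xi|$, $\xi\in\pi_x$, as $d(x)\to\infty$. Then*
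$$\Omega=\{q_0,\dots,q_n\}\cup\{\phi_k(x\cdot e-c_kt+z):\ 1\le k\le n,\ e\in\mathcal E,\ z\in\mathbb R\}.$$

If $d$ is bounded, then $\Omega=\{1\}$. Thus both conjectures hold under (H2), and the limits are identified for general $f$.

**Corollary D (compactly supported data).** *If $U$ is bounded, there are $C^1$ functions $r_k(t,\nu)$, defined for large $t$ and $\nu\in\mathbb S^{N-1}$, such that*
$$\sup_{x\ne0}\Big|u(t,x)-\sum_{k=1}^n\big[\phi_k\big(|x|-r_k(t,x/|x|)\big)-q_k\big]\Big|\to0 .$$
*Uniformly in $\nu$, we have $\partial_tr_k\to c_k$, $r_{k+1}-r_k\to\infty$ and $|\nabla_\nu r_k|\le C$.*

This covers degenerate and semistable platforms, equal speeds, and pushed or pulled leading fronts.

We do not treat $f'(0)>0$ with $f$ merely $C^1$. We also do not compute the $o(t)$ corrections to the front positions. For their class of $f$, Du and Matano find these corrections up to $O(1)$ when the speeds are distinct, and they allow some data not covered by (H3).

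### Method

Both $u_t$ and $\nabla u$ solve the linearized equation. Hence $v=-\nabla u/u_t$ is a martingale along the backward diffusion with drift $2\nabla\log u_t$, which is a Doob transform. A bounded martingale has bounded expected quadratic variation. So the diffusion sees an almost planar solution at most times, and it behaves like a characteristic with direction $-v$.

We show that $|v|$ is close to $1/c$ both early and late along this path. A martingale that stays on a sphere is constant. The characteristic is therefore straight, and it must end at an almost nearest point of $U$.

Sections 2–4 prepare this argument. They adapt the barriers of Aronson and Weinberger [AW], the Li–Yau method [LY] (used for KPP equations in [GWZ]), Zlatoš's idea that upper levels catch up with lower ones [Z], and sliding in time [BH].

## 2. Preliminaries

Put $M=\max|f'|$, $m=f'(0)$ and $L=\partial_t-\Delta-f'(u)$. Every platform other than $0$ has $f'\le0$. Constants $C$ may depend on $u$ and on fixed levels and speeds, but not on the variables $t,x,y,r$.

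We write $\langle x\rangle=(|x|^2+R^2)^{1/2}$, with $R$ large and fixed in each use. Then
$$|\nabla\langle x\rangle|^2=1-\frac{R^2}{\langle x\rangle^2},\qquad \Delta\langle x\rangle\le \frac NR,\qquad \Delta e^{\lambda\langle x\rangle}\le\Big(\lambda^2+\frac{\lambda N}R\Big)e^{\lambda\langle x\rangle}.$$

We have $e^{-Mt}e^{t\Delta}u_0\le u\le e^{Mt}e^{t\Delta}u_0$. Together with interior estimates, this gives
$$u\le Ce^{Mt-d^2/(8t)}\quad(t>0),\qquad |u_t|+|\nabla u|\le Ce^{Mt-d^2/(16t)}\quad(t\ge1).\tag{2.1}$$
Since $Lu_t=0$ and $L\nabla u=0$, both $u_t$ and $\nabla u$ are uniformly locally bounded in $W^{1,2}_p$ for $t\ge1$ and every $p<\infty$. Hence $u_t,\nabla u,\nabla u_t,D^2u$ are bounded for $t\geq1$, and they converge locally uniformly in (1.2). The set $\Omega$ is compact and translation invariant.

A decreasing solution of $\Psi''+\gamma\Psi'+f(\Psi)=0$ corresponds, through $p(\Psi)=-\Psi'$, to a positive solution of $p'=\gamma-f/p$. Away from the platforms,
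$$P'=c(s)-\frac fP,\qquad (p-P)'=\gamma-c(s)+\frac{f}{pP}(p-P).\tag{2.2}$$
We use two standard consequences of the Riccati equations for $\phi_k''/\phi_k'$ and $\phi_k'/(\phi_k-q_k)$. First, $P'$ is bounded. Second, as $s\downarrow q_k$, the ratio $P(s)/(s-q_k)$ tends to a real root of $\lambda^2-c_k\lambda+f'(q_k)$. In particular $c_n^2\ge4m$.

A *$\gamma$-arc from $A$ to $a$* is a solution $\Psi$ on an interval $[0,\ell]$ with $\Psi(0)=A$, $\Psi'(0)=0$, $f(A)>0$, $\Psi'<0$ on $(0,\ell]$, and $\Psi(\ell)=a$.

**Lemma 1.** *Let $1\le k\le n$.*

* *(a) Up to translation, $\phi_k$ is the only decreasing front of speed $c_k$ with upper limit $q_{k-1}$.*
* *(b) If $0<\gamma<c_k$, there is a $\gamma$-arc from $A$ to $0$ for all $A<q_{k-1}$ close to $q_{k-1}$.*
* *(c) If $a\in(q_k,q_{k-1})$, then for all $A<q_{k-1}$ close to $q_{k-1}$ there is a $\gamma$-arc from $A$ to $a$ with some $\gamma>c_k$.*
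* *(d) Let $\gamma>c_k$, $\lambda>0$ and $\lambda^2-\gamma\lambda+f'(q_k)<0$. There is a Lipschitz function $p>0$ on $(q_k,1]$ such that $p'+f/p\le\gamma$, and $p(s)=\lambda(s-q_k)$ near $q_k$.*

*Proof.* Let $I\subset(q_k,q_{k-1})$ be a left neighbourhood of $q_{k-1}$ on which $f>0$. Suppose $p>0$ solves $p'=\gamma-f/p$ on $I$, with $p(q_{k-1}-)=0$. The coefficient of $p-P$ in (2.2) is positive on $I$, and $p-P\to0$ at $q_{k-1}$. Hence $p=P$ on $I$ if $\gamma=c_k$, and $p>P$ on $I$ if $\gamma<c_k$. This proves (a).

For $A\in I$ and $\gamma>0$, let $p_A$ be the orbit starting from $(\Psi,\Psi')=(A,0)$. For $s\in I$ with $s<A$ we have $0<p_A(s)^2\le2\int_s^Af$. As $A\uparrow q_{k-1}$, the functions $p_A$ increase to a solution $p$ of the kind just considered. If $\gamma=c_k$, then $p=P$, which is positive down to $a$. Continuous dependence, first on $A$ and then on $\gamma$, gives (c).

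If $\gamma<c_k$, continue $p$ downwards. Since $\gamma<c(s)$ there, (2.2) keeps $p>P$ as long as $p>0$. So $p$ can tend to zero only at a platform. It would then define a front contradicting minimality. Hence $p>0$ on $[0,q_{k-1})$, and (b) follows by continuous dependence.

For (d), choose $\lambda_1\ge\lambda$ with $\lambda_1>P'(q_k+)$ and $\lambda_1^2-\gamma\lambda_1+f'(q_k)<0$. On a short interval $(q_k,q_k+\eta]$ put $p=\mu(s)(s-q_k)$, where $\mu$ equals $\lambda$ near $q_k$ and increases to $\lambda_1$ slowly in the variable $\log(s-q_k)$. Then
$$p'+\frac fp=\mu+(s-q_k)\mu'+\frac{f(s)}{(s-q_k)\mu}\le\gamma,$$
and $p>P$ at $q_k+\eta$. Continue upwards by $p'=\gamma-f/p$. Now $\gamma>c(s)$, so (2.2) keeps $p>P$ between platforms. Just below each platform $f>0$, so $p-P$ increases there. Thus $p$ stays positive up to $1$. ∎

Arcs give the following spreading statement.

**(S)** *Suppose there is a $\gamma$-arc from $A$ to $a$, and let $0<\gamma'<\gamma$. There is $R_0$ with the following property. If a solution is at least $A$ on $B_{R_0}(y)$ at time $t_1$, and at least $a$ on $[t_1,\infty)\times B_{R_0+r}(y)$, then it is at least $A$ on $\overline{B_r(y)}$ at time $t_1+r/\gamma'$.*

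To see this, extend the arc by $A$ to the left, take $R>(N-1)/(\gamma-\gamma')$, and put $R_0=R+\ell$. Then $\Psi(|x-y|-R-\gamma'(t-t_1))$ is a subsolution on the expanding ball where its argument is at most $\ell$, and its boundary value is $a$.

## 3. Arrival times

Put $K=2/c_1$.

**Lemma 2.** *For each $A\in(0,1)$ we have $T_A\le C+Kd$, and there is $\tau_A$ such that*
$$u(t+\tau,x+z)\ge\min\{u(t,x),A\}\qquad\text{for }t>0,\ \tau\ge\tau_A+K|z|.\tag{3.1}$$

*Proof.* By (H1), Lemma 1(b) and (S), the solution with datum $\theta\mathbf 1_{B_\rho}$ exceeds $A$ when $t\ge C+K|x|$. By compactness and the strong maximum principle, there is $A_0<1$ such that $u(t,x)\ge A_0$ and $t\ge1$ imply $u(t,\cdot)\ge\theta$ on $B_\rho(x)$. We may assume $A\ge A_0$. By (H3), it follows that $u(t,x)>A$ for $t\ge C+Kd(x)$.

Let $W(t,x)=u(t+\tau,x+z)$. If $\tau_A$ is large, then $W>A$ on $\{0\}\times U$, and also wherever $u\ge A$. For $t\ge1$ the latter follows from the choice of $A_0$. For $t<1$ it follows because $d$ is bounded at such points, by (2.1).

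Therefore $(\min\{u,A\}-W)_+$ is a bounded subsolution of $\partial_t-\Delta-M$ with zero initial trace. It vanishes identically. ∎

In particular,
$$u(t,y)\ge a\qquad\text{for }t\ge T_a(x)+\tau_a+K|x-y|.\tag{3.2}$$

The next lemma is the only place where (H2) is used.

**Lemma 3.** *Suppose $m>0$, and let $\varphi=\log u$ and $0<\varepsilon\le\frac12$. Wherever $u$ is small enough and $t$ is large enough, depending on $\varepsilon$,*
$$\text{(a)}\quad \varphi_t\ge(1-\varepsilon)(|\nabla\varphi|^2+m),\qquad\qquad\text{(b)}\quad \varphi_t\ge2(1-\varepsilon)m .$$

*Proof.* Put $\varrho=f(u)/u$, $\varrho_1=f'(u)-\varrho$ and $\mathcal P=\partial_t-\Delta-2\nabla\varphi\cdot\nabla$. Then $\varrho_1=O(u^\alpha)$, and
$$\varphi_t=\Delta\varphi+|\nabla\varphi|^2+\varrho,\qquad \mathcal P\varphi_t=\varrho_1\varphi_t,\qquad \mathcal P|\nabla\varphi|^2=-2|D^2\varphi|^2+2\varrho_1|\nabla\varphi|^2 .$$

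(a) Fix $R$ large and $\eta$ small. Suppose $t_0\ge R+2$ and $u(t_0,x_0)$ is small enough. By compactness and the strong maximum principle, $\varrho\ge(1-\varepsilon/2)m$ and $|\varrho_1|\le\eta$ on $[t_0-R,t_0]\times B_R(x_0)$. On this cylinder set
$$Q=(1-\varepsilon)|\nabla\varphi|^2-\varphi_t+(1-\tfrac\varepsilon2)m,\qquad Z=Q+\varepsilon|\nabla\varphi|^2\le-\Delta\varphi,$$
and $\xi=1-|x-x_0|^2/R^2-(t_0-t)/R$.

If (a) fails at $(t_0,x_0)$, the maximum of $\xi^2Q$ over $\{\xi\ge0,\ t\le t_0\}$ exceeds $\varepsilon m/2$. At a maximum point, each of $1$, $\xi^{-2}$, $|\nabla\varphi|^2$ and $|\varphi_t|$ is at most $C_\varepsilon Z$. The identities above give
$$\mathcal PQ\le-Z^2/N+C_\varepsilon\eta Z^2 .$$
The conditions $\nabla(\xi^2Q)=0$ and $\mathcal P(\xi^2Q)\ge0$ give
$$\mathcal PQ\ge-CR^{-1}Q\,(\xi^{-2}+\xi^{-1}|\nabla\varphi|)\ge-C_\varepsilon Z^2/R .$$
These are incompatible for large $R$ and small $\eta$.

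(b) Fix a large $t_1$. We first show that $\varphi_t(t_1,x)\to\infty$ as $u(t_1,x)\to0$.

By (a) and the boundedness of $u_t$, there is $\Lambda>0$ such that $Y=u_t+\Lambda u\ge u$ for $t\ge t_1-2$. Then $|Y_t-\Delta Y|\le CY$. Comparing $Y$ with the heat flow of $Y(t_1-2,\cdot)$ gives $Y(s,x)\le CY(t_1,x)$ for $s\in[t_1-1,t_1]$. Hence, for $0<\delta<1$,
$$u(t_1,x)-u(t_1-\delta,x)\le C\delta\,Y(t_1,x),$$
with $C$ independent of $\delta$. If $u(t_1,x)\to0$, then $d(x)\to\infty$ by (H3) and Harnack's inequality. The heat kernel bounds then give $u(t_1-\delta,x)/u(t_1,x)\to0$. So $\liminf Y/u\ge1/(C\delta)$ for every $\delta$, which proves the claim.

Let $\omega=2(1-\varepsilon)m$ and $\beta=\min\{\alpha,\varepsilon/2\}$. For small $a$, consider
$$F=\omega-\varphi_t-\omega(u/a)^\beta\qquad\text{on }\{u\le a,\ t\ge t_1\}.$$
It is bounded above, and it is negative where $u=a$ or $t=t_1$. Where $F>0$, part (a) with $\varepsilon/2$ gives $0<\varphi_t<\omega$ and $|\nabla\varphi|^2\le(1-\varepsilon)m$. At such points
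$$\mathcal Pu^\beta=\beta u^\beta\big(\varrho-(1+\beta)|\nabla\varphi|^2\big)\ge\tfrac14\beta\varepsilon m\,u^\beta .$$
Thus $\mathcal PF\le C\omega u^\alpha-\frac14\omega\beta\varepsilon m(u/a)^\beta\le0$ there, if $a$ is small. The drift of $\mathcal P$ is bounded on $\{F>0\}$, so the maximum principle gives $F\le0$. Since $\varepsilon$ is arbitrary, (b) follows. ∎

If $m>0$, fix $a_*\in(0,q_{n-1})$ such that Lemma 3 with $\varepsilon=\frac12$ applies for $u\le a_*$, and put $J=[0,a_*]$. If $m\le0$, put $J=\emptyset$.

Fix $\omega_0\in(0,c_1^2/16]$, with $\omega_0\le m$ if $m>0$, and let $\zeta=\omega_0/4$. For $R\ge4KN$,
$$\Delta e^{\omega_0K\langle x\rangle}\le\tfrac12\omega_0\,e^{\omega_0K\langle x\rangle}.\tag{3.3}$$

**Lemma 4.** *Let $q=q_k$ with $k\ge1$. The estimate*
$$u(t,x)-q\le Ce^{\omega(t-T_a(x))}\tag{3.4}$$
*holds in each of the following cases.*

* *$f'(q)\le0$, $\omega=\omega_0$, and $a>q$ is so close to $q$ that $f(s)\le\zeta(s-q)$ on $[q,a]$.*
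* *$q=0$, $m>0$, $0<\omega<2m$ and $0<a\le a_*$. In this case any two such functions $T_a$ differ by a bounded amount.*

*Proof.* In the first case let $T=T_a(x)$, and consider the cone
$$\{(s,y):\ s>0,\ s+K|y-x|<T-C_1\}.$$
For large $C_1$, Lemma 2 shows that $u<a$ in the cone and that its base does not meet $U$. The function $e^{\omega_0(s+K\langle y-x\rangle-T+C_1)}$ is at least $1$ outside the cone. By (3.3) it is a supersolution of $\partial_t-\Delta-\zeta$. Hence it dominates $u-q$ everywhere. Take $y=x$.

In the second case, $u_t\ge mu$ where $u\le a_*$ and $t$ is large. With (3.2), this bounds the differences of the $T_a$. We may therefore take $a$ so small that $u_t\ge\omega u$ where $u\le a$ and $t\ge t_1$. Integrating up to time $T_a(x)$ proves (3.4) for $t_1\le t\le T_a(x)$. For $t\ge T_a(x)$ it is trivial. For $t<t_1$ use $a\,u(t,x)\le u(t+t_1+\tau_a,x)$, which follows from (3.1). ∎

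**Proposition 5.** *Let $a,A\in(q_k,q_{k-1})$ and $0<\gamma_-<c_k<\gamma_+$. There is $C$ such that:*

* *(i) $|T_A-T_a|\le C$;*
* *(ii) $T_a(x)\le T_a(y)+|x-y|/\gamma_-+C$;*
* *(iii) if $t_0:=\inf_{B_r(x)}T_a\ge C$, then $T_a(x)\ge t_0+r/\gamma_+-C$;*
* *(iv) $T_a(x)/d(x)\to1/c_k$ as $d(x)\to\infty$.*

*Proof.* **Step 1: (iii) for one level $a$ near $q=q_k$, independent of $\gamma_+$.** Fix $\gamma\in(c_k,\gamma_+)$. Choose $\lambda>0$, $\omega$ and $a$ such that (3.4) holds and
$$\lambda^2-\gamma\lambda+f'(q)<0,\qquad \lambda^2+\sup_{q<s\le a}\frac{f(s)}{s-q}<\omega .$$
If $f'(q)\le0$, take $a$ and $\omega$ from Lemma 4, and $\lambda$ small. Otherwise $\gamma>2\sqrt m$, and we take $\lambda$ just below $\sqrt m$, $\omega$ just below $2m$, and $a$ small. In this second case Lemma 4 transfers the conclusion to the fixed level $a_*$.

If $t_0$ is large, $B_r(x)$ does not meet $U$. In $(0,t_0)\times B_r(x)$ we have $u<a$ and $u-q\le Ce^{\omega(t-t_0)}$. Comparison with $Ce^{\omega(t-t_0)+\lambda(\langle y-x\rangle-r)}$ gives
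$$u(t_0,y)\le q+Ce^{\lambda(\langle y-x\rangle-r)} .$$
This also holds trivially outside the ball.

Take $p$ from Lemma 1(d). Define $\Phi=1$ on $(-\infty,0]$ and $\Phi'=-p(\Phi)$ on $(0,\infty)$. Then $\Phi(z)-q$ is a positive multiple of $e^{-\lambda z}$ for large $z$. So, for a suitable constant $C_2$, the function
$$\bar u(t,y)=\Phi(z),\qquad z=r-C_2-\gamma_+(t-t_0)-\langle y-x\rangle,$$
dominates $u$ at time $t_0$. Where $z>0$,
$$\bar u_t-\Delta\bar u-f(\bar u)\ge p(\bar u)\Big(\gamma_+-\gamma-\frac NR+p'(\bar u)\frac{R^2}{\langle y-x\rangle^2}\Big).$$

Choose $z_0$ such that $\Phi(z)<a$ and $p'(\Phi(z))=\lambda$ for $z\ge z_0$. Restrict to times with $\gamma_+(t-t_0)\le r-C_2-z_0-R^2$. Then $z\le z_0$ forces $\langle y-x\rangle\ge R^2$, so $\bar u$ is a supersolution when $R$ is large. At these times $u(t,x)\le\bar u(t,x)<a$. This proves (iii) for this $a$.

**Step 2: (i).** Keep this $a$, and let $A$ be close to $q_{k-1}$. Lemma 1(c) gives a $\gamma$-arc from $A$ to $a$ with $\gamma>c_k$. Choose $c_k<\gamma_+<\gamma'<\gamma$. By (S) and (3.2), for $|x-y|\le r$,
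$$T_A(x)\le\max\{T_A(y),\,T_a(y)+Kr\}+r/\gamma'+C .$$
If $T_a(x)$ exceeds a constant $C_r$, then (3.2) and Step 1 give $y\in B_r(x)$ with
$$T_a(y)\le T_a(x)-r/\gamma_++C.\tag{3.5}$$
Fix $r$ large. Then $T_a(y)\le T_a(x)-1$ and
$$(T_A-T_a)(x)\le\max\{(T_A-T_a)(y),\,Kr\}.$$
After finitely many such steps we reach a point where $T_a\le C_r$. There $d$ is bounded by (2.1), so $T_A$ is bounded by Lemma 2. Hence $T_A-T_a\le C$.

The levels $a$ and $A$ can be taken arbitrarily close to $q_k$ and $q_{k-1}$. So (i) holds in general, and therefore so does (iii).

**Step 3.** Statement (ii) follows from Lemma 1(b), (S), (3.2) and (i). Taking $y\in U$ in (ii) gives $\limsup T_a/d\le1/c_k$. Iterating (3.5) gives $d(x)\le rT_a(x)/(r/\gamma_+-C)+C_r'$. Since $r$ can be large and $\gamma_+$ close to $c_k$, this proves (iv). ∎

## 4. Limit solutions

Let $w$ be given by (1.2), and suppose it is not identically a platform. Call $k$ *active* if $w$ takes a value in $(q_k,q_{k-1})$.

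If $k$ is active, then (3.2) and Proposition 5(i) show that $T_a(x_i)-t_i$ is bounded for each $a\in(q_k,q_{k-1})$. Hence $w(\cdot,0)$ takes all values in this interval. By Proposition 5(iv), $d(x_i)/t_i\to c_k$. So all active indices have the same speed $c$.

Let $j$ and $l$ be the smallest and largest active indices. Then $\sup w=q_{j-1}$ and $\inf w=q_l$. Lemma 4, Proposition 5(ii) and interior estimates give, for every $\gamma\in(0,c)$,
$$|w-q_l|+|w_t|\le C_{w,\gamma}\,e^{\omega_0(t+|x|/\gamma)}.\tag{4.1}$$

Fix a compact set $\mathcal K\subset(0,1)$ containing no platform, such that $f'\le\zeta$ outside $\mathcal K\cup J$. If $m>0$, we also require $[a_*/2,a_*]\subset\mathcal K$.

**Proposition 6.** *Every nonconstant $w\in\Omega$ satisfies $w_t>0$.*

*Proof.* For $\tau>0$ let $D(t,x)=w(t,x)-w(t+\tau,x)$. We claim that if $D$ is positive somewhere, then it is positive at a point where the interval $[w(t+\tau,x),w(t,x)]$ meets $\mathcal K$.

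Suppose not. By Lemma 3, $w(\cdot,x)$ cannot cross a level in the interior of $J$ downwards. So $D_+$ is a subsolution of $\partial_t-\Delta-\zeta$. Apply (4.1) with $\gamma=1/K$ at time $t-s$, and then (3.3). This gives
$$D_+(t,x)\le Ce^{\omega_0(t-s)+(\zeta+\omega_0/2)s+\omega_0K\langle x\rangle}\to0\qquad(s\to\infty),$$
which proves the claim.

Suppose that $D$ is positive somewhere for some $w\in\Omega$ and some $\tau>0$. Let $\tau_*$ be the supremum of all such $\tau$. It is finite by the claim and (3.1) with $A>\max\mathcal K$. By continuity, $w(\cdot+\tau_*,\cdot)\ge w$ for all $w\in\Omega$.

Let $\tau\to\tau_*$ through such values, translate the points given by the claim to the origin, and pass to a limit. We obtain $w\in\Omega$ with $w(0,0)=w(\tau_*,0)\in\mathcal K$. By the strong maximum principle, $w(t+\tau_*,x)=w(t,x)$ for $t\le0$. This contradicts (4.1), because $q_l\notin\mathcal K$.

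Thus $w_t\ge0$ for all $w\in\Omega$. If $w$ is nonconstant and $w_t$ vanishes at a point, then $w_t$ vanishes at all earlier times. By (4.1), $w\equiv q_l$, a contradiction. ∎

This proves the first part of Theorem A. By compactness it has the following consequence. For each compact set $\mathcal K'\subset(0,1)$ containing no platform, there is $\delta>0$ such that
$$u_t\ge\delta\quad\text{and}\quad d(x)\ge\tfrac34c_1t\qquad\text{whenever }u(t,x)\in\mathcal K'\text{ and }t\text{ is large}.\tag{4.2}$$

**Lemma 7.** *Let $w\in\Omega$ be nonconstant. If $-\nabla w/w_t$ equals a constant vector $v$ at time $t_0$, then $w=\phi_k(x\cdot e-c_kt+z)$ for $t\ge t_0$, for some $k$ and $z$, where $e=c_kv$ is a unit vector.*

*Proof.* The function $\nabla w+vw_t$ is a bounded solution of the linearized equation, so it vanishes for $t\ge t_0$. Thus $w=\Psi(t-v\cdot x)$ there.

Choose $s>t_0$ such that $a=\Psi(s)$ is not a platform. By (3.2) and $w_t>0$, on each bounded subset of $\{v\cdot x\ge0\}$ and for large $i$,
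$$|T_a(x_i+x)-t_i-s-v\cdot x|\le\tau_a+1 .$$
Proposition 5(ii) and (iii), applied on large balls in this set, give $|v|=1/c$. So for $t\ge t_0$, $w$ is a decreasing planar front with speed $c=c_j$ and upper limit $q_{j-1}$. Lemma 1(a) concludes the proof. ∎

The solution $u$ itself need not increase in time everywhere. The next lemma controls the defect.

**Lemma 8.** *There are constants $t_*,K_1,\delta>0$ and a function $\psi\ge0$ such that, for $t\ge t_*$,*
$$|\nabla u|\le K_1u_t+\psi,\qquad L\psi\ge-Ce^{-\delta t}(u_t)_+,\qquad \psi\le Ce^{-\delta t}\ \text{ where }d\ge\tfrac34c_1t .$$

*Proof.* By (4.2) and Lemma 3(a), we can choose $t_*$ and $K_1$ so that $|\nabla u|\le K_1u_t$ where $u\in\mathcal K\cup J$ and $t\ge t_*$. For each unit vector $e$, the function $(e\cdot\nabla u-K_1u_t)_+$ is then a subsolution of $\partial_t-\Delta-\zeta$.

Let $\lambda=c_1/8$. Mollify $d$ at a large scale to obtain $\tilde d$ with $|\tilde d-d|\le C$, $|\nabla\tilde d|\le1$ and $|\Delta\tilde d|\le\lambda$. The function $\psi_0=C_0e^{\lambda(c_1t/2-\tilde d)}$ satisfies
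$$(\partial_t-\Delta)\psi_0\ge\frac{c_1^2}{32}\psi_0\ge\zeta\psi_0 .$$
For large $C_0$, (2.1) and comparison give $|\nabla u|\le K_1u_t+\psi_0$ for $t\ge t_*$.

If $m\le0$, take $\psi=\psi_0$. Otherwise take $\psi=\beta(u)\psi_0$, where $0\le\beta\le1$ is smooth, vanishes on $[0,a_*/2]$ and equals $1$ on $[a_*,1]$. The first and third assertions follow. Where $u\notin\mathcal K$ we have $L\psi\ge0$. Where $u\in\mathcal K$, (4.2) gives $|L\psi|\le C\psi_0\le Ce^{-\delta t}u_t$. ∎

## 5. The backward characteristic

On $\{u_t>0\}$ define
$$h=u_t,\qquad v=-\frac{\nabla u}{h},\qquad b=\frac{\nabla h}{h},\qquad \mathcal A=-\partial_t+\Delta+2b\cdot\nabla .$$
Since $Lh=0$, we have $\mathcal A(g/h)=-Lg/h$ for every $g$. Also $\operatorname{div}(hv)=f(u)-h$. Direct computation gives
$$\mathcal Av=0,\qquad \mathcal A\log h=|b|^2-f'(u),\qquad b\cdot v=\frac{f(u)}h-1-\operatorname{div}v .\tag{5.1}$$

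Fix a sequence (1.2) with nonconstant limit $w$, of speed $c$. We write $(\bar t,\bar x)$ for $(t_i,x_i)$. All limits below are taken as $i\to\infty$. Put
$$S_*=\bar t-\sqrt{\bar t},\qquad g=\psi+e^{M(t-2\bar t)},\qquad \mathcal G=\{(t,x):\sqrt{\bar t}\le t\le\bar t,\ h>g\}.$$
On $\overline{\mathcal G}$ we have $|v|\le K_1+1$ and $h\ge e^{-2M\bar t}$. In particular $b$ and $\nabla v$ are bounded there for each $i$. Moreover $h(\bar t,\bar x)\to w_t(0,0)>0$ and $g(\bar t,\bar x)\to0$.

Let $X$ solve
$$dX_s=2b(\bar t-s,X_s)\,ds+\sqrt2\,dW_s,\qquad X_0=\bar x,$$
where $W$ is a Brownian motion. We stop it at the time $\sigma$ when $(\bar t-s,X_s)$ first reaches $\{h=g\}$, or at $\sigma=S_*$ if this has not happened earlier.

The drift is bounded, so Girsanov's theorem gives a weak solution which is unique in law and Markov. Itô's formula holds for functions in $W^{1,2}_{p,\mathrm{loc}}$ with $p$ large [K, §2.10], and the generator is $\mathcal A$. Functions under time integrals are evaluated at $(\bar t-s,X_s)$.

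By Lemma 8, $\mathcal A(g/h)\le Ce^{-\delta t}$ on $\mathcal G$. Therefore
$$\mathbb P(\sigma<S_*)\le\frac gh(\bar t,\bar x)+Ce^{-\delta\sqrt{\bar t}}\to0.\tag{5.2}$$
On $\{\sigma=S_*\}$, combining $h\ge e^{-2M\bar t}$ with (2.1) at time $\sqrt{\bar t}$ gives
$$d(X_{S_*})\le C\bar t^{\,3/4}.\tag{5.3}$$
By (5.1), the process $V_s=v(\bar t-s\wedge\sigma,X_{s\wedge\sigma})$ is a bounded martingale, and
$$2\,\mathbb E\int_0^\sigma|\nabla v|^2ds=\mathbb E|V_\sigma|^2-|V_0|^2\le(K_1+1)^2.\tag{5.4}$$

**Proposition 9.** *Let $S=S_i\to\infty$ with $S\le S_*$. There is a process $\kappa_s\ge0$, defined for $s\le\sigma$, such that*
$$\kappa_s\le c\big(u(\bar t-s,X_s)\big)^2,\qquad \kappa_s|V_s|^2\le1,\tag{5.5}$$
$$\mathbb E\sup_{s\le S\wedge\sigma}\Big|X_s-\bar x+\int_0^s\kappa V\Big|=o(S).\tag{5.6}$$
*Moreover,*
$$\mathbb E\,\big|\log h(\bar t-S\wedge\sigma,X_{S\wedge\sigma})\big|=o(S).\tag{5.7}$$

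*Proof.* Fix $\varepsilon\in(0,1)$. Below, $C$ is independent of $\varepsilon$, and neither $C$ nor $C_\varepsilon$ depends on $i$. We take $i$ large depending on $\varepsilon$.

**Step 1: correctors.** Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $0$ near the platforms, and equal to $1$ outside their $\varepsilon'$-neighbourhoods. The number $\varepsilon'$ is chosen in Step 3 and depends only on $\varepsilon$. Since $\int ds/P$ diverges on each side of a platform, we can make $\sup|P\chi'|$ as small as we wish.

Define bounded $C^2$ functions $G$ and $\Gamma$ on $[0,1]$ by
$$G'=\chi P'/P,\qquad \Gamma'=c(\cdot)\chi/P .$$
With $\chi=\chi(u)$, put
$$\begin{aligned}
E_1&=\mathcal A\big(G(u)\big)-\chi\,\big(|b|^2-f'(u)\big),\\
E_2&=\mathcal A\big(\Gamma(u)v\big)+\chi\,\big(2b+c(u)^2v\big),\\
E_3&=\chi\,\big(c(u)^2|v|^2-1\big),
\end{aligned}$$
and $E=|E_1|+|E_2|+|E_3|$. Because $\mathcal Av=0$, the quantity $E$ is a continuous function of $(u,\nabla u,D^2u,h,\nabla h)$ on $\{h>0\}$. It vanishes where $u\notin\operatorname{supp}\chi$. By (4.2), $E\le C_\varepsilon$ on $\mathcal G$.

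We evaluate $E$ on an exact front $\phi_k(x\cdot e-c_kt)$. There $v=e/c_k$ and $b=-P'e$. By (2.2), any function $F$ with $F'=\vartheta/P$ satisfies
$$\mathcal A\big(F(u)\big)=\vartheta(2P'-c_k)+P\vartheta' .$$
Also $P'^2+PP''=c_kP'-f'$. Hence, on an exact front,
$$E_1=P\chi'P',\qquad E_2=P\chi'e,\qquad E_3=0 .$$
We choose $\chi$ so that $E\le\varepsilon/2$ on all these fronts.

**Step 2: the path rarely sees anything else.** Call a point of $\mathcal G$ *bad* if $E>\varepsilon$ there. We claim that there is $\eta>0$ with the following property for large $i$: the stopped diffusion started at any bad point with $t\ge\sqrt{\bar t}+1$ satisfies $\mathbb E|V_1-V_0|^2\ge\eta$.

Otherwise there is a sequence of bad points, with $i\to\infty$, along which this expectation tends to $0$. Centre $u$ at these points and pass to a limit $\tilde w\in\Omega$. It is nonconstant, because $\tilde w(0,0)\in\operatorname{supp}\chi$. Thus $\tilde w_t>0$, while $g\to0$ near these points by (4.2) and Lemma 8.

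So each centred cylinder $[-1,0]\times B_R$ eventually lies in $\mathcal G$, and the drift is uniformly bounded on it. By Girsanov's theorem, the diffusion stays in the cylinder and ends in any prescribed smaller ball with probability bounded below. It follows that $-\nabla\tilde w/\tilde w_t$ is constant at time $-1$. By Lemma 7, $\tilde w$ is an exact front for $t\ge-1$. This contradicts $E>\varepsilon$ at the centres, and proves the claim.

By the Markov property, for $s\le S_*-1$,
$$\eta\,\mathbb P\big(s<\sigma,\ (\bar t-s,X_s)\text{ is bad}\big)\le\mathbb E|V_{s+1}|^2-\mathbb E|V_s|^2 .$$
Integrating in $s$, the expected time spent at bad points is at most $1+(K_1+1)^2/\eta$. Hence
$$\mathbb E\int_0^{S\wedge\sigma}E\,ds\le\varepsilon S+C_\varepsilon.\tag{5.8}$$

**Step 3: near the platforms.** Put $\mu=4m$ where $u\in J$, and $\mu=0$ elsewhere. Then $\mu\le c(u)^2$. We claim that, if $\varepsilon'$ is small, then on $\mathcal G\cap\{\chi<1\}$,
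$$\mu|v|^2\le1+\varepsilon,\qquad \big|b+\tfrac12\mu v\big|^2\le|b|^2-f'(u)+\varepsilon+C|\nabla v|.\tag{5.9}$$
Near a platform with $f'\le0$ this is immediate. The remaining case is $m>0$ and $u\le\varepsilon'$. There Lemma 3 gives $4m|v|^2\le1+o(1)$ and $f(u)/h\le\frac12+o(1)$, where $o(1)$ refers to $u\to0$ and $t\to\infty$. The last identity in (5.1) then yields
$$|b+2mv|^2=|b|^2+4m\,b\cdot v+4m^2|v|^2\le|b|^2-m+o(1)+C|\nabla v|,$$
which proves (5.9).

Let $Q=(1-\chi)|b+\frac12\mu v|^2$. By (5.1) and (5.9),
$$\mathcal A\big(\log h-G(u)\big)=(1-\chi)\big(|b|^2-f'(u)\big)-E_1\ge Q-\varepsilon-C|\nabla v|-E .$$
The function $\log h$ is bounded above, and it is bounded below at the starting point. Itô's formula, (5.4) and (5.8) therefore give
$$\mathbb E\int_0^{S\wedge\sigma}Q\,ds+\mathbb E\,\big|\log h(\bar t-S\wedge\sigma,X_{S\wedge\sigma})\big|\le C\varepsilon S+C_\varepsilon\sqrt S.\tag{5.10}$$
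Since $\varepsilon$ is arbitrary, this proves (5.7).

**Step 4: the drift.** Put
$$\kappa^0=\chi c(u)^2+(1-\chi)\mu,\qquad \kappa=\frac{\kappa^0}{1+\varepsilon+|E_3|}.$$
Then (5.5) holds by (5.9). For $Y=x+\Gamma(u)v$ we have
$$\mathcal AY=-\kappa^0v+(1-\chi)(2b+\mu v)+E_2,$$
and hence
$$|\mathcal AY+\kappa v|\le2\sqrt Q+C(\varepsilon+E).$$
We have $|Y-x|\le C_\varepsilon$. By (5.4), the martingale part of $Y$ has expected quadratic variation at most $C_\varepsilon S$ up to time $S\wedge\sigma$. Doob's inequality, (5.8) and (5.10) now bound the left side of (5.6) by $C\sqrt\varepsilon\,S+C_\varepsilon S^{3/4}$. Letting $\varepsilon=\varepsilon_i\to0$ slowly enough proves (5.6). ∎

## 6. Proof of Theorem A

It remains to prove the distance estimate. It suffices to treat $(t,x)=(0,0)$. Indeed, for other points we shift the sequence and note that $\mathcal N_{\varepsilon/2}(x_i+x)$ lies within $o(1)$ of $\mathcal N_\varepsilon(x_i)$.

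For random quantities, $o(\cdot)$ is meant in probability. By (5.2), we may argue on the event $\sigma=S_*$. Recall that $d(\bar x)=c\bar t+o(\bar t)$.

**Step 1: $|V|$ reaches $1/c$ early.** Choose $S_0\to\infty$ so slowly that $S_0=o(\bar t)$ and, for $0\le s\le S_0$ and $|y|\le S_0^2$,
$$u(\bar t-s,\bar x+y)>q_l,\qquad h(\bar t-s,\bar x+y)\le2w_t(-s,y).$$
This is possible because $w>q_l$ and $w_t>0$.

Apply Proposition 9 with $S=S_0$. Since $\kappa V$ is bounded, the path stays in this cylinder with probability tending to $1$. There $\kappa\le c^2$, so
$$|X_{S_0}-\bar x|\le c^2\int_0^{S_0}|V_s|\,ds+o(S_0).$$
On the other hand, (5.7) and (4.1) give $|X_{S_0}-\bar x|\ge\gamma S_0-o(S_0)$ for each $\gamma<c$. Since $\mathbb E|V_s|$ is nondecreasing in $s$, we conclude that
$$\mathbb E|V_{S_0}|\ge1/c-o(1).\tag{6.1}$$

From now on we use Proposition 9 with $S=S_*$.

**Step 2: the path does not approach $U$ too quickly.** Let $D(s)=c(\bar t-s)-d(X_s)$, so that $D(0)=o(\bar t)$. Fix $\eta>0$ and $a\in(q_l,q_{l-1})$.

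For large $i$, Proposition 5(iv) and (3.2) show that $D(s)\ge\eta\bar t$ implies $u(\bar t-s,X_s)\ge a$. In that case (5.5) gives $\kappa_s|V_s|\le\sqrt{\kappa_s}\le c$. By (5.6), $D$ increases by at most $o(\bar t)$ on any interval on which $D\ge\eta\bar t$, uniformly over such intervals. Since $\eta$ is arbitrary,
$$d(X_s)\ge c(\bar t-s)-o(\bar t)\qquad\text{uniformly for }s\le S_*.\tag{6.2}$$

**Step 3: $V$ is almost constant.** Fix $\eta\in(0,1)$ and let $s_1=(1-\eta)\bar t$. By (6.2) and (5.3),
$$|X_{S_*}-X_{s_1}|\ge c\eta\bar t-o(\bar t).$$
By (5.5), $\kappa|V|\le1/|V|$. So (5.6) shows that, with probability tending to $1$, there is $s\in[s_1,S_*]$ with $|V_s|\le1/c+\eta$.

Stop the bounded submartingale $|V|^2$ at the first such time, or at $S_*$ if there is none. Together with (6.1), this gives
$$c^{-2}-o(1)\le\big(\mathbb E|V_{S_0}|\big)^2\le\mathbb E|V_{S_0}|^2\le\mathbb E|V_{s_1}|^2\le(c^{-1}+\eta)^2+o(1).$$
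For $S_0\le s\le s_1$ it follows that
$$\mathbb E|V_s-V_{S_0}|^2=\mathbb E|V_s|^2-\mathbb E|V_{S_0}|^2\le C\eta+o(1).$$
Since $\eta$ is arbitrary,
$$|V_{S_0}|=1/c+o(1),\qquad \int_0^{S_*}|V_s-V_{S_0}|\,ds=o(\bar t).\tag{6.3}$$

**Step 4: the endpoint.** Let $\Lambda=\int_0^{S_*}\kappa\,ds$. By (5.5), (5.6) and (6.3),
$$\bar x-X_{S_*}=\Lambda V_{S_0}+o(\bar t),\qquad \Lambda|V_{S_0}|^2\le\bar t+o(\bar t).$$
Thus $|\bar x-X_{S_*}|\le c\bar t+o(\bar t)$. By (5.3) there is $y\in U$ within $o(\bar t)$ of $X_{S_*}$. It satisfies
$$d(\bar x)\le|\bar x-y|\le(1+o(1))\,d(\bar x),\qquad \frac{\bar x-y}{|\bar x-y|}=cV_{S_0}+o(1).$$
Hence the bounded random variable $\operatorname{dist}(cV_{S_0},\mathcal N_\varepsilon(\bar x))$ tends to $0$ in probability. Since $V_0=\mathbb EV_{S_0}$, Jensen's inequality gives
$$\operatorname{dist}\big(cV_0,\operatorname{conv}\mathcal N_\varepsilon(\bar x)\big)\to0 .$$
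Finally, $V_0\to-\nabla w(0,0)/w_t(0,0)$. ∎

## 7. Proofs of Theorem B and the corollaries

**Proof of Theorem B.** Suppose $d(x)$ is large. By (4.2), $T_{a_k}(x)$ is then the only time at which $u(\cdot,x)=a_k$. So $T_{a_k}$ is $C^1$ there, and its gradient is $-\nabla u/u_t$ evaluated at $(T_{a_k}(x),x)$.

*(1) implies (2).* Let $w$ be a nonconstant limit (1.2). Pass to a subsequence along which $(x_i-\xi_i)/|x_i-\xi_i|\to e$, where $\xi_i\in\pi_{x_i}$. By Theorem A and (1), $-c\nabla w/w_t\equiv e$. By Lemma 7, $w$ is a terrace front with direction $e$.

Taking $t_i=T_{a_k}(x_i)$ gives the second limit in (1.4). The first is Proposition 5(iv). The third holds because $T_{a_k}\ge T_{a_{k+1}}$ and no element of $\Omega$ takes both values $a_k$ and $a_{k+1}$.

*(2) implies (1).* Let $T=T_{a_1}$. By (2), $c_1|\nabla T|\to1$ as $d\to\infty$. Starting from $x$, follow an integral curve of $\nabla T/|\nabla T|$ for length $d(x)$, and call the endpoint $z$. Since $T$ increases along the curve, $d$ stays large on it. Proposition 5(iv) gives $d(z)=(2+o(1))d(x)$.

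Let $y\in U$ with $|x-y|\le(1+\varepsilon)d(x)$. Then $|z-y|\ge d(z)$, so
$$|(z-x)-(x-y)|^2=2|z-x|^2+2|x-y|^2-|z-y|^2\le(C\varepsilon+o(1))\,d(x)^2 .$$
This proves (1).

*Proof of (1.3).* Take any sequence (1.2) along which $T_{a_k}(x_i)-t_i\to s_k\in[-\infty,\infty]$ for every $k$.

Suppose some $s_k$ is finite. Then $w(s_k,0)=a_k$, so $w=\phi_k(x\cdot e-c_k(t-s_k))$. By (1.4), $s_j=+\infty$ for $j<k$ and $s_j=-\infty$ for $j>k$. The sum in (1.3) therefore tends to $\phi_k(c_ks_k)=w(0,0)$.

If no $s_k$ is finite, no index is active, so $w$ is a platform. It lies below $a_k$ when $s_k=+\infty$ and above $a_k$ when $s_k=-\infty$. The sum again tends to $w(0,0)$. ∎

**Proof of Corollary C.** Let $\xi\in\pi_x$, and let $y\in U$ satisfy $|x-y|\le(1+\varepsilon)d(x)$, with $\varepsilon\le1$. Put $r=|y-\xi|/d(x)$. Expanding $|x-y|^2$ gives $r^2-2r\,\mathcal O(x)_+\le3\varepsilon$. Hence $r\le2\,\mathcal O(x)_++\sqrt{3\varepsilon}$, and (1.1) implies condition (1) of Theorem B.

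The proof of that theorem shows that the direction of every limiting front lies in $\mathcal E$. Conversely, if $e\in\mathcal E$ is attained along $x_i$, the choice $t_i=T_{a_k}(x_i)$ produces $\phi_k(x\cdot e-c_kt)$. The translates of these fronts, and their limits, give the remaining elements. ∎

In [HR2] the invasion property is stated with the datum $\mathbf 1_{B_\rho}$. That form implies (H1). Indeed, for $\theta$ near $1$ and $R$ large, the solution from $\theta\mathbf 1_{B_R}$ dominates the solution from $\mathbf 1_{B_\rho}$ at time $1$. Outside a fixed ball this follows from the heat kernel bounds, and inside it the first solution is arbitrarily close to $1$.

**Proof of Corollary D.** Condition (1) of Theorem B holds, and (1.4) gives $c_k\nabla T_{a_k}(x)-x/|x|\to0$. So, for large $t$, the equation $T_{a_k}(r\nu)=t$ defines a $C^1$ function $r=r_k(t,\nu)$. By (1.4), $\partial_tr_k\to c_k$ and $r_{k+1}-r_k\to\infty$.

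The quantities $c_k(T_{a_k}(x)-t)$ and $|x|-r_k(t,x/|x|)$ differ by $o(1)$ along any sequence on which the latter is bounded. If the latter tends to $\pm\infty$, so does the former. Hence (1.3) gives the stated formula.

Finally, by Jones' lemma [J], the normal line to a level set of $u(t,\cdot)$ at a regular point outside $\operatorname{conv}\overline U$ meets $\operatorname{conv}\overline U$. This gives $|\nabla_\nu r_k|\le C$. ∎
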